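\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,algorithm,algpseudocode}
\usepackage[hidelinks]{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{theorem*}{Theorem}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\Play}{\textsc{Play}}
\newcommand{\Merge}{\textsc{Merge}}
\newcommand{\Pack}{\textsc{Pack}}
\newcommand{\Finish}{\textsc{Finish}}

\title{Massively Parallel Ruling Sets with Sublinear Memory:\\
Distance Three, and Triple-Logarithmic Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a randomized algorithm that finds a $3$-ruling set of any graph in $O((\log\log n)^2)$ rounds of the MPC model with $n^\delta$ memory per machine. With near-linear total memory, it takes $O((\log\log n)^3)$ rounds. This is an exponential improvement on the $\widetilde O(\log^{1/14} n)$-round algorithm of [KPP, FSTTCS'20]. We also find an $8$-ruling set in $O(\log\log\log n)$ rounds. The published bounds for general graphs are polylogarithmic for every constant ruling distance.

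Our algorithms group the nodes into clusters and repeatedly reduce the number of clusters that a neighborhood meets. The main technical step is to break symmetry between clusters with a random \emph{tournament} in place of random ranks. One lucky rank can block every candidate near a node, whereas in a tournament the candidates succeed almost independently. This works until neighborhoods meet $2^{O(\sqrt{\log n})}$ clusters, which is the point from which graph exponentiation can finish the computation.
\end{abstract}

\section{Introduction}
We study ruling sets in the Massively Parallel Computation (MPC) model when each machine holds only a small part of the node set. Let $G=(V,E)$ have $n$ nodes and $m$ edges. An independent set $I$ is a \emph{$\beta$-ruling set} if every node is at most $\beta$ hops from $I$. The case $\beta=1$ is the Maximal Independent Set (MIS) problem. In applications such as metric facility location, any constant $\beta$ gives a constant approximation~\cite{BHP12}.

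Our main contribution is a $\poly(\log\log n)$-round algorithm for $\beta=3$ with strongly sublinear memory. With \emph{linear} memory per machine, Cambus, Kuhn, Pai, and Uitto~\cite{CKPU23} find a $2$-ruling set in $O(1)$ rounds, so in that regime ruling sets are as easy as $(\Delta+1)$-coloring. Their algorithm collects subgraphs with $\Theta(n)$ edges on one machine. With sublinear memory the two problems have stayed far apart. Coloring takes $O(\log\log\log n)$ rounds~\cite{CFGUZ19,RG20}, while the published ruling set algorithms take $\log^{\Omega(1)}n$ rounds for every constant $\beta$. Our second contribution is to reach the coloring bound for a constant $\beta$.

In the sublinear memory MPC model~\cite{KSV10,GSZ11}, the edges are spread over machines with $O(n^\delta)$ words each, where $\delta\in(0,1)$ is a constant and a word has $O(\log n)$ bits. In each round, the machines compute locally and then exchange messages. What a machine sends or receives in one round must fit in its memory. The \emph{total memory} is the sum over all machines.

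\begin{theorem*}[Main Theorem]
For every constant $\delta\in(0,1)$, there are randomized MPC algorithms with $O(n^\delta)$ words per machine that compute, with high probability,\footnote{That is, with probability at least $1-n^{-a}$ for any desired constant $a$. We abbreviate this as w.h.p. Logarithms are in base $2$, and $\widetilde O$ hides $\poly(\log\log n)$ factors in round bounds.}
\begin{enumerate}
\item a $3$-ruling set in $O((\log\log n)^2)$ rounds with $O(m+n^{1+\delta})$ total memory;
\item a $3$-ruling set in $O((\log\log n)^3)$ rounds with $O((m+n)\log n)$ total memory;
\item an $8$-ruling set in $O(\log\log\log n)$ rounds with $O(m+n^{1+\delta})$ total memory.
\end{enumerate}
\end{theorem*}

Kothapalli, Pai, and Pemmaraju~\cite{KPP20} asked whether $2$-ruling sets can be found in $\poly(\log\log n)$ rounds in this model. Our result is one hop short of that, and their question remains open.

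\subsection{Previous Works on Ruling Sets and MIS}
Let $\Delta$ be the maximum degree. With sublinear memory, Ghaffari and Uitto~\cite{GU19} compute an MIS in $\widetilde O(\sqrt{\log\Delta})$ rounds. For constant $\beta\ge2$, the fastest published algorithm is that of~\cite{KPP20}. It takes $\widetilde O(\log^{1/(2^{\beta+1}-2)}\Delta)$ rounds with roughly $m+n^{1+\delta}$ total memory, and the exponent is larger when the total memory is near-linear. Deterministic algorithms with polylogarithmic round bounds appear in~\cite{GP24,JKPS25}. For graphs of arboricity $2^{\poly(\log\log n)}$, Baumecker, Latypov, Maus, and Uitto~\cite{BLMU26} find a $2$-ruling set in $O(\log\log\log n)$ rounds.

In the LOCAL model, sparsification~\cite{KP12,BKP14} and the MIS algorithm of~\cite{Gha16,RG20} give $\beta$-ruling sets in $O(\beta\log^{1/\beta}\Delta)+\poly(\log\log n)$ rounds. Gfeller and Vicari~\cite{GV07} reduce the degree at a doubly exponential rate, at the cost of a ruling distance of $O(\log\log n)$. Flin et al.~\cite{FGHMN26} bring this distance down to $2$ when no ball of radius $4$ contains a large independent set.

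For constant $\beta$, randomized LOCAL algorithms need $\Omega(\log\log n/\log\log\log n)$ rounds~\cite{BBKO22}. The standard transfer of LOCAL lower bounds to MPC, which concerns component-stable algorithms and assumes the one-versus-two cycles conjecture, takes a logarithm~\cite{GKU19,CDP21}. Part 3 of the Main Theorem matches the logarithm of the LOCAL bound.

\subsection{A High-Level Technical Overview of Our Algorithm}
Sampling nodes can replace the maximum degree by its square root, but each such step adds a hop to the ruling distance. We measure progress differently. The uncovered nodes are grouped into clusters, and we maintain a bound $K$ on the number of clusters that a neighborhood meets. A cluster is handled on a single machine, so its diameter does not enter the ruling distance.

Suppose that every $2$-hop neighborhood meets $O(K^{3/2})$ clusters. Select each cluster with probability $K^{-3/4}$ and let the selected clusters absorb their neighbors. A neighborhood then meets $O(K^{3/4})$ of the enlarged clusters. A node that was not absorbed is adjacent to few of the old clusters. This replaces $K$ by $K^{4/5}$.

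It remains to cover every node $v$ whose $2$-hop neighborhood meets $K^{3/2}$ clusters. Each of these clusters computes an MIS of its own nodes, which contains a \emph{candidate} within $3$ hops of $v$. Candidates of different clusters may be adjacent. The usual remedy, as in Luby's algorithm~\cite{Luby86}, is to give the clusters random ranks. But a single cluster may be adjacent to all the candidates of $v$, and with probability $1/\poly(K)$ it outranks all of them. This failure probability is too large once $K=n^{o(1)}$.

We therefore use a comparison that is not transitive. Each cluster enters a tournament with probability $K^{-9/8}$, and a separate fair coin decides each match. Except with probability $2^{-\Omega(\log^2K)}$, every candidate of $v$ is adjacent to at most $\frac18\log K$ other entering clusters. A candidate whose cluster entered then wins all of its matches with probability at least $K^{-1/8}$. There are $\Omega(K^{3/8})$ such candidates, and they use almost disjoint sets of coins, even when they face the same opponents.

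The failure probability is polynomially small as long as $K\ge2^{\Omega(\sqrt{\log n})}$. When $K$ falls below this value, each cluster picks a maximal set of its nodes at pairwise distance at least $3$. The picked nodes induce a graph of degree $O(K)$. An MIS of this graph is a $3$-ruling set, and graph exponentiation finds it in $O(\log\log n)$ rounds.

When degrees are large, clusters do not fit on a machine. We then look only at a sample of each cluster, taken at some rate $p$, and count a cluster roughly by the probability that its sample is seen.

\begin{definition}[Weight and Sparse Families]\label{def:weight}
A \emph{family} $\cP$ is a collection of disjoint node sets, called \emph{clusters}. The nodes in these sets are the \emph{members} of $\cP$. For a rate $p\in(0,1]$, the \emph{weight} of a node set $Y$ is
\[
w_{\cP}(Y)=\sum_{C\in\cP}\min\{1,\;p\,|C\cap Y|\}.
\]
The family is \emph{$K$-sparse} if the closed neighborhood of every member has weight at most $K$.
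\end{definition}

With samples, one run of the process divides the maximum degree by $n^{\Omega(1/\log\log n)}$, so $O(\log\log n)$ runs suffice. For the triple-logarithmic bound we stop merging much earlier, at $K=n^{1/\poly(\log\log n)}$, and use graph exponentiation from there.

Several ingredients come from earlier work. Growing sampled clusters by one hop goes back to the spanner construction of Baswana and Sen~\cite{BS07}. Clusterings in which each node is near few clusters are used for network decomposition in~\cite{GGHIR23}. From~\cite{CKPU23} we take the ideas of covering a node through the many sampled nodes around it and of setting unlucky nodes aside. Lemma~\ref{lem:finish} adapts the residual sparsity argument for greedy MIS~\cite{ACGMW15,GGKMR18}.

\section{Parallel 3-Ruling-Set}\label{sec:algorithm}
Fix constants $a\ge1$ and, without loss of generality, $\delta\le1/2$. The input is a graph $G$ and a number $N$ such that every closed neighborhood has at most $N$ nodes. The reader may take $N=n$; smaller values are needed only in Section~\ref{sec:linear}. The known results that we use are stated in Section~\ref{sec:tools}.

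Let $c$ be the constant of Theorem~\ref{thm:mis} for failure probability $N^{-a-4}$, and let $\eta=\sqrt{\delta/(10c)}$. Put
\begin{gather*}
\lambda=\log N,\qquad J=\lceil4\log\lambda\rceil,\qquad W=N^{\delta/(10J)},\qquad K_0=2^{\eta\sqrt\lambda},\\
R=\lceil100(a+1)/\eta^2\rceil,\qquad T_0=\lceil c\log(2K_0)+(\log\lambda)^c\rceil .
\end{gather*}
We assume that $N$ is at least a sufficiently large constant $N_0(a,\delta)$. In particular,
\begin{equation}\label{eq:parameters}
\lambda^{40}\le K_0\le W,\qquad (2W)^{J+1}\le N^{\delta/5},\qquad (2K_0+1)^{T_0+3}\le N^{\delta/5}.
\end{equation}
The last inequality holds because its left side is $N^{c\eta^2+o(1)}$. We call an event \emph{unlikely} if its probability is $O(N^{-a-1})$.

Algorithm~\ref{alg:main} maintains an independent set $I$ and a set $A$ of \emph{active} nodes. A node is \emph{covered} if it is within $3$ hops of $I$ in $G$. A node leaves $A$, and its cluster, when it is set aside or at the end of the subroutine that covers it. The clusters of two families $\cP_1$ and $\cP_2$ together partition $A$.

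An iteration of the outer loop is a \emph{phase}. The graph $F$ stays fixed during a phase, and $B_r(v)$ is the set of nodes within $r$ hops of $v$ in $F$, whether or not they are still active.

\begin{algorithm}[ht]
\caption{Parallel 3-Ruling-Set}\label{alg:main}
\begin{algorithmic}[1]
\Statex \textbf{Input}: A graph $G=(V,E)$ whose closed neighborhoods have at most $N$ nodes.
\State $I\gets\emptyset$, $A\gets V$, $\Delta\gets N$.
\While{$\Delta\ge1$}
  \State $F\gets G[A]$, $p\gets\min\{1,W/\Delta\}$, $K\gets W$, $\cP_1\gets\{\{v\}:v\in A\}$, $\cP_2\gets\emptyset$.\label{line:init}
  \While{$K>K_0$}
    \State Run $\Play(\cP_1)$ $R$ times, and then $\Play(\cP_2)$ $R$ times.\label{line:play}
    \State Run \Merge.
    \State For $t=1,2$, set aside all members $v$ of $\cP_t$ with $w_{\cP_t}(B_1(v))>K^{4/5}$.\label{line:aside1}
    \State $K\gets K^{4/5}$.
  \EndWhile\label{line:endinner}
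  \State Run $\Finish(\cP_1)$, and then $\Finish(\cP_2)$.
  \State Set aside all active nodes $v$ with $|B_1(v)\cap A|>\Delta/\sqrt W$.\label{line:aside2}
  \State $\Delta\gets\Delta/\sqrt W$.
\EndWhile
\Statex \textbf{Output}: The set $I$.
\end{algorithmic}
\end{algorithm}

To \emph{draw samples} for a family, sample each member independently with probability $p$, using fresh randomness. Let $i$ be the number of merges completed in the current phase. A cluster $C$ is \emph{overloaded} if it contains more than $(2W)^{i+1}$ sampled nodes, or if it meets a ball $B_1(u)$ that contains more than $2W$ sampled nodes. Let $H_C$ be the set of sampled nodes of $C$, except that $H_C=\emptyset$ when $C$ is overloaded. The subroutines are as follows.

\begin{description}
\item[$\Play(\cP)$.] Draw samples, and let $S_C$ be the lexicographically first MIS of $F[H_C]$. The \emph{rivals} of $x\in S_C$ are the clusters $C'\ne C$ such that $x$ has a neighbor in $S_{C'}$. Each cluster \emph{enters} independently with probability $K^{-9/8}$. For each pair of entering clusters, an independent fair coin decides which one \emph{beats} the other. A node $x\in S_C$ joins $I$ if $C$ enters and beats every entering rival of $x$.

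\item[\Merge.] Draw samples for $\cP_1\cup\cP_2$, and \emph{select} each cluster independently with probability $K^{-3/4}$. If $v$ is active and $B_1(v)$ meets $H_C$ for some selected $C$, then $v$ picks one such $C$ and \emph{moves} to a new cluster $C^+$. The new $\cP_1$ consists of the clusters $C^+$. The new $\cP_2$ consists of all the old clusters, without the nodes that moved.

\item[$\Pack(\cP)$.] Draw samples. For each $C$, start with $Z_C=\emptyset$, scan $H_C$ by increasing identifier, and add $x$ to $Z_C$ unless $Z_C$ already meets $B_2(x)$. Return $Z=\bigcup_CZ_C$.

\item[$\Finish(\cP)$.] Let $Z=\Pack(\cP)$, and let $Z'$ consist of the nodes of degree at most $2K_0$ in $F[Z]$. Run the $T_0$-round algorithm of Theorem~\ref{thm:mis} on $F[Z']$, with size parameter $N$ and degree bound $2K_0$. A node joins $I$ if that algorithm chooses it and none of its neighbors.
\end{description}

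\begin{theorem}\label{thm:valid}
Algorithm~\ref{alg:main} outputs an independent set that covers every node that is not set aside.
\end{theorem}
\begin{proof}
Only active nodes join $I$, and they are not adjacent to earlier nodes of $I$. Nodes that join in the same call of \Finish{} are non-adjacent by definition. If two adjacent nodes joined in the same call of \Play, they would lie in different clusters, each of which beats the other. After the last phase we have $\Delta<1$. Since $v\in B_1(v)$, Line~\ref{line:aside2} of that phase leaves no active node.
\end{proof}

The rest of this section shows that a given node is rarely set aside.

\subsection{Structural Properties of the Clusters}
The following properties hold for all outcomes of the random choices. Hence the later lemmas apply to each call of a subroutine, conditioned on any history before it.

\begin{lemma}\label{lem:invariants}
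There are $O(J)$ phases, and each has at most $J$ merges. In every phase:
\begin{enumerate}
\item $|B_1(v)|\le\Delta\le N$ for all nodes $v$ of $F$;
\item after $i$ merges, every cluster has at most $(2W)^i\Delta$ nodes;
\item $\cP_1$ and $\cP_2$ are each $K$-sparse whenever a subroutine is called.
\end{enumerate}
\end{lemma}
\begin{proof}
Each phase divides $\Delta$ by $N^{\delta/(20J)}$. After $J$ merges we have $\log K\le(4/5)^J\lambda\le1$, so the inner loop has ended. Property 1 holds initially and is restored by Line~\ref{line:aside2}. Property 2 holds for singletons. If $C^+$ is created in merge $i+1$, then $C^+\subseteq\bigcup_{x\in H_C}B_1(x)$, so $|C^+|\le(2W)^{i+1}\Delta$. For Property 3, the singletons satisfy $w_{\cP_1}(B_1(v))\le p\Delta\le W$. Line~\ref{line:aside1} restores sparsity after each merge, and removing nodes never increases a weight.
\end{proof}

We say that a cluster $C$ \emph{hits} a set $Y$ if some node of $C\cap Y$ is sampled. This definition ignores whether $C$ is overloaded.

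\begin{lemma}\label{lem:samples}
Suppose that samples are drawn for a family $\cP$.
\begin{enumerate}
\item For a fixed set $Y$, the clusters hit $Y$ independently, and the expected number that do lies between $w_\cP(Y)/2$ and $w_\cP(Y)$.
\item For a fixed node $v$, the probability that an overloaded cluster meets $B_2(v)$ is at most $N^5e^{-W/3}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Clusters are disjoint. A cluster with $k$ nodes in $Y$ hits $Y$ with probability $1-(1-p)^k$, which lies between $\frac12\min\{1,pk\}$ and $\min\{1,pk\}$.

By Lemma~\ref{lem:invariants}, the expected number of sampled nodes is at most $W(2W)^i$ in a cluster and at most $W$ in a ball $B_1(u)$. By Lemma~\ref{lem:chernoff}, each count exceeds twice its bound with probability at most $e^{-W/3}$. A cluster $C$ meets at most $N|C|\le N^{2+\delta/5}$ balls $B_1(u)$, so it is overloaded with probability at most $N^3e^{-W/3}$. At most $N^2$ clusters meet $B_2(v)$.
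\end{proof}

\subsection{Covering and Merging}
The next lemma is the central step of the analysis.

\begin{lemma}\label{lem:play}
Let $\cP$ be $K$-sparse, where $K_0\le K\le W$, and let $v$ be a node of $F$ with $w_\cP(B_2(v))\ge K^{3/2}$. After one call of $\Play(\cP)$, the node $v$ is covered with probability at least $1-2^{-(\log K)^2/100}$.
\end{lemma}
\begin{proof}
We reveal the randomness in three steps.

\emph{The samples.} Let $\ell=\lceil K^{3/2}/4\rceil$. By Lemmas~\ref{lem:samples} and~\ref{lem:chernoff}, the following all hold except with probability $e^{-K^{3/2}/16}+N^5e^{-W/3}+N^3e^{-K/3}$:
\begin{itemize}
\item at least $\ell$ clusters hit $B_2(v)$;
\item no overloaded cluster meets $B_2(v)$;
\item for every member $x\in B_3(v)$, at most $2K$ clusters hit $B_1(x)$.
\end{itemize}
Fix such samples, and fix distinct clusters $C_1,\dots,C_\ell$ that hit $B_2(v)$. The set $H_{C_j}$ meets $B_2(v)$ and is dominated by $S_{C_j}$, so we can fix a candidate $x_j\in S_{C_j}\cap B_3(v)$. Each candidate has at most $2K$ rivals. It suffices to show that some candidate joins $I$.

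\emph{The entering clusters.} Let $r=\lceil\frac18\log K\rceil$. By a union bound over sets of $r$ rivals, the probability that at least $r$ rivals of $x_j$ enter is at most
\[
\bigl(2K\cdot K^{-9/8}\bigr)^r\le K^{-r/9}\le2^{-(\log K)^2/72}.
\]
The expected number of entering clusters among $C_1,\dots,C_\ell$ is at least $K^{3/8}/4$. So, except with probability $\ell\,2^{-(\log K)^2/72}+e^{-K^{3/8}/32}$, every candidate has at most $r-1$ entering rivals and at least $K^{3/8}/8$ of the clusters $C_j$ enter. Fix such an outcome.

\emph{The coins.} For an entering $C_j$, let $\mathcal E_j$ be the event that $x_j$ joins $I$. It prescribes the values of at most $r-1$ coins, so $\Pr[\mathcal E_j]\ge2^{-(r-1)}\ge K^{-1/8}$. Each of these coins belongs to a pair that contains $C_j$, so it is used by at most one other event. Thus $\mathcal E_j$ shares coins with at most $r-1$ other events. We can therefore greedily choose at least $K^{3/8}/(8r)$ events that use disjoint sets of coins. They are mutually independent, so they all fail with probability at most $e^{-K^{1/4}/(8r)}$.

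Since $\lambda^{40}\le K\le W\le N$, every error term above other than $\ell\,2^{-(\log K)^2/72}$ is at most $2^{-\lambda^2}\le2^{-(\log K)^2}$. As $\ell\le K^{3/2}$ and $K$ is large, the terms sum to at most $2^{-(\log K)^2/100}$.
\end{proof}

A node to which Lemma~\ref{lem:play} does not apply has few clusters around it, and merging helps such a node.

\begin{lemma}\label{lem:merge}
Let $K\ge\lambda^{40}$, and let $\cP=\cP_1\cup\cP_2$ just before a call of \Merge. If $v$ is active and $w_\cP(B_2(v))\le2K^{3/2}$, then it is unlikely that $v$ is set aside in the following execution of Line~\ref{line:aside1}.
\end{lemma}
\begin{proof}
Suppose that $v$ moves and is set aside. Then more than $K^{4/5}\ge4K^{3/4}$ new clusters $C^+$ meet $B_1(v)$. If $C^+$ meets $B_1(v)$, then $C$ is selected and hits $B_2(v)$. The number of such clusters $C$ is a sum of independent indicators with mean at most $2K^{3/4}$. It exceeds $4K^{3/4}$ with probability at most $e^{-2K^{3/4}/3}$.

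Suppose instead that $v$ does not move and is set aside. The old clusters only lose nodes, so this requires $w_\cP(B_1(v))>K^{4/5}$. In that case, the expected number of selected clusters that hit $B_1(v)$ is at least $K^{1/20}/2\ge\lambda^2/2$. The node $v$ moves unless there is no such cluster or an overloaded cluster meets $B_1(v)$. This has probability at most $e^{-\lambda^2/2}+N^5e^{-W/3}$.
\end{proof}

\subsection{Degree Reduction}
When the inner loop ends, both families are $K_0$-sparse. The nodes of $Z_C$ are at pairwise distance at least $3$ in $F$, so the output of \Pack{} satisfies
\begin{equation}\label{eq:pack}
|B_1(u)\cap Z_C|\le1\qquad\text{for every node $u$ and every cluster $C$.}
\end{equation}
This turns a bound on the number of clusters into a bound on the degree.

\begin{lemma}\label{lem:finish}
Let $\cP$ be $K_0$-sparse, and let $u$ be a node of $F$. It is unlikely that $B_1(u)$ still contains more than $\Delta/(2\sqrt W)$ members of $\cP$ after $\Finish(\cP)$.
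\end{lemma}
\begin{proof}
We first show that, barring an unlikely event, all but $\Delta/(2\sqrt W)$ members in $B_1(u)$ are within $2$ hops of $Z$. By Lemma~\ref{lem:samples}, it is unlikely that an overloaded cluster meets $B_1(u)$. The argument uses only clusters that meet $B_1(u)$, so we may analyze \Pack{} without the overload rule.

Scan all members of $\cP$ by increasing identifier, and reveal whether a member is sampled when it is reached. Call $x\in C$ \emph{free} if $Z_C$ does not meet $B_2(x)$ at that moment. Whether $x$ is free is determined before its own sample is revealed. Let $k=\lfloor\Delta/(2\sqrt W)\rfloor+1$. The probability that $B_1(u)$ contains $k$ free members and the first $k$ of them are all unsampled is at most $(1-p)^k$. This is $0$ if $p=1$, and at most $e^{-\sqrt W/2}$ if $p=W/\Delta$. Outside this event, one of two cases occurs.
\begin{itemize}
\item Some free member in $B_1(u)$ is sampled. It joins $Z$ and is within $2$ hops of all of $B_1(u)$.
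\item Fewer than $k$ members in $B_1(u)$ are free. All the others are within $2$ hops of $Z$.
\end{itemize}

It remains to show that, barring an unlikely event, every $z\in Z\cap B_3(u)$ ends up within one hop of $I$. By~\eqref{eq:pack}, the degree of $z$ in $F[Z]$ is at most the number of clusters that hit $B_1(z)$. Except with probability $N^3e^{-K_0/3}$, this number is at most $2K_0$ for all members $z\in B_3(u)$. Then $Z\cap B_3(u)\subseteq Z'$.

Now fix $Z'$ and $z\in Z'$. The graph $F[Z']$ may have more than $N$ nodes, so let $F_z$ be its subgraph induced by the nodes within $T_0+3$ hops of $z$ in $F[Z']$. By~\eqref{eq:parameters}, $F_z$ has at most $N$ nodes. With the same random bits, the nodes within $2$ hops of $z$ in $F[Z']$ give the same outputs in $F_z$ as in $F[Z']$. The run on $F_z$ yields an MIS except with probability $N^{-a-4}$, and when it does, $z$ or a neighbor of $z$ joins $I$. A union bound over $B_3(u)$ completes the proof.
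\end{proof}

\subsection{Counting the Uncovered Nodes}
\begin{lemma}\label{lem:uncovered}
Algorithm~\ref{alg:main} leaves any given node uncovered with probability at most $N^{-a}$.
\end{lemma}
\begin{proof}
Fix a node $v$, an execution of Line~\ref{line:play}, and $t\in\{1,2\}$. Suppose that afterwards $v$ is active and $w_{\cP_t}(B_2(v))\ge K^{3/2}$. Weights do not increase during this line, so Lemma~\ref{lem:play} applied to each of the $R$ calls of $\Play(\cP_t)$, and each call failed to cover $v$. This has probability at most
\[
2^{-R(\log K_0)^2/100}=N^{-R\eta^2/100}\le N^{-a-1}.
\]
If it happens for neither $t$, then $v$ is inactive or satisfies the hypothesis of Lemma~\ref{lem:merge}. So $v$ is unlikely to be set aside in any given execution of Line~\ref{line:aside1}. The same holds for Line~\ref{line:aside2}, by Lemma~\ref{lem:finish} with $u=v$ applied to both families. These lines are executed $O(J^2)$ times, and $O(J^2N^{-a-1})\le N^{-a}$ for large $N$. Theorem~\ref{thm:valid} gives the claim.
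\end{proof}

\section{Implementation of Parallel 3-Ruling-Set}
We now prove the three parts of the Main Theorem.

\subsection{Sublinear Memory MPC Model}
Sorting and prefix sums take $O(1)$ rounds and linear total memory~\cite{GSZ11}. Within the same bounds we can group records by a key, remove duplicates, compute a sum or minimum in each group, and send a value to all records of a group.

\begin{lemma}\label{lem:implement}
Let $N\le n$. On a graph with $n'\le n$ nodes and $m'$ edges, Algorithm~\ref{alg:main} runs in $O((\log\log N)^2)$ rounds with $O(n^\delta)$ words per machine and $O(m'+n'N^\delta)$ total memory. Each call of \Play, \Merge, or \Pack{} takes $O(1)$ rounds.
\end{lemma}
\begin{proof}
A cluster is named by the node whose singleton it descends from, followed by one bit per merge. We label every edge with the states and cluster names of its endpoints. A constant number of groupings then finds the overloaded clusters, the moves, the weights $w_{\cP_t}(B_1(v))$, and the covered nodes.

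By~\eqref{eq:parameters}, $|H_C|\le N^{\delta/5}$, so $F[H_C]$ fits on one machine, which computes $S_C$. A coin is needed only for pairs $\{C,C'\}$ with an edge between $S_C$ and $S_{C'}$. We group these edges by their pair and toss one coin per group.

For \Pack, each node $u$ lists the pairs of nodes in $B_1(u)$ that lie in a common set $H_C$. By the overload rule, it lists $O(W^2)$ pairs. After duplicates are removed, the at most $N^{2\delta/5}$ pairs of a cluster fit on one machine, which computes $Z_C$.

The MIS algorithm in \Finish{} takes $O(\log T_0)=O(J)$ rounds and $O(n'N^\delta)$ total memory, by~\eqref{eq:parameters} and Lemma~\ref{lem:gather}. So each of the $O(J)$ phases takes $O(J)$ rounds.
\end{proof}

Take $N=n$ and apply a union bound to Lemma~\ref{lem:uncovered}. This gives the first part.

\begin{theorem}
A $3$-ruling set can be computed w.h.p.\ in $O((\log\log n)^2)$ rounds with $O(n^\delta)$ words per machine and $O(m+n^{1+\delta})$ total memory.
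\end{theorem}

\subsection{Near-Linear Total Memory}\label{sec:linear}
To save memory, we start with a constant $N$ and increase it as the number of uncovered nodes falls.

\begin{theorem}
A $3$-ruling set can be computed w.h.p.\ in $O((\log\log n)^3)$ rounds with $O(n^\delta)$ words per machine and $O((m+n)\log n)$ total memory.
\end{theorem}
\begin{proof}
Let $b_0\ge\max\{4,N_0\}$ be a constant power of two, and let $M=b_0(m+n)$. We maintain an independent set $I$, the set $U$ of nodes it does not cover, and a number $b$ with $|U|\le M/b$. Initially $I=\emptyset$ and $b=b_0$.

While $b^2<n$, let $U'$ be the set of nodes of $U$ whose degree in $G$ is less than $b^2$. Then $|U\setminus U'|\le2m/b^2\le M/b^2$. Run Algorithm~\ref{alg:main} on $G[U']$ with $N=b^2$. Since $\delta\le1/2$, this needs $O(m+(M/b)b^{2\delta})=O(M)$ total memory. By Lemma~\ref{lem:uncovered}, the expected number of uncovered nodes of $U'$ is at most $M/b^3$. By Markov's inequality, their number is at most $M/b^2$ with probability at least $3/4$.

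We run $\Theta(\log n)$ independent copies in parallel and add the output of the best copy to $I$. The set $I$ stays independent because no node of $U$ is adjacent to it. W.h.p.\ we now have $|U|\le2M/b^2$, and we replace $b$ by $b^2/2$.

Each iteration squares $b/2$, so $b^2\ge n$ after $O(\log\log n)$ iterations. We then run Algorithm~\ref{alg:main} on $G[U]$ with $N=n$. This needs $O(m+(M/\sqrt n)\,n^\delta)=O(M)$ total memory and covers all of $U$ w.h.p.
\end{proof}

\subsection{Triple-Logarithmic Time}
In this subsection $N=n$ and $\lambda=\log n$. We use $p=1$, so $w_\cP(Y)$ is the number of clusters that meet $Y$. We first need a variant of the algorithm that is local enough to be simulated by graph exponentiation. Two extra hops let it work without tournaments.

\begin{lemma}\label{lem:local}
There is a LOCAL algorithm that computes a $5$-ruling set of any graph with at most $n$ nodes w.h.p., using $T=\poly(\log\log n)$ rounds and $\poly(\log n)$ random bits per node.
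\end{lemma}
\begin{proof}
Run a single phase with $F$ equal to the input graph, $p=1$, and no overload rule. Start with singletons and $K=n$, and continue the inner loop while $K>\lambda^{40}$. A node now counts as covered if it is within $5$ hops of $I$. Every member of a family is within $2$ hops of the set that \Pack{} returns for it.

Replace Line~\ref{line:play} by the following step, for $t=1$ and then $t=2$. Each cluster of $\cP_t$ enters independently with probability $1/K$. Apply \Pack{} to the entering clusters, and add an MIS of $F[Z]$ to $I$. Since $\cP_t$ is $K$-sparse, w.h.p.\ the neighborhood of each member meets $O(\lambda)$ entering clusters. By~\eqref{eq:pack}, $F[Z]$ then has degree $O(\lambda)$, and Theorem~\ref{thm:mis} finds the MIS in $\poly(\log\log n)$ rounds.

Every node of an entering cluster is now within $3$ hops of $I$. If at least $K^{3/2}$ clusters of $\cP_t$ meet $B_2(v)$, then one of them enters except with probability $e^{-\sqrt K}$, and $v$ is covered. So w.h.p.\ every node that remains active satisfies the hypothesis of Lemma~\ref{lem:merge}. The proof of that lemma applies with the overload term omitted, so w.h.p.\ no node is set aside.

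When $K\le\lambda^{40}$, apply \Pack{} to $\cP_1$ and add an MIS of $F[Z]$ to $I$. Then do the same for what remains of $\cP_2$. These graphs have degree at most $\lambda^{40}$, and afterwards every node is covered. Only active nodes ever join $I$, so $I$ is independent.

There are at most $J$ merges. After $i$ of them, a cluster lies within $i$ hops of the node whose singleton it descends from. That node can make the random choices of the cluster and compute $Z_C$ in $O(J)$ rounds. It is responsible for at most $2^J=\poly(\log n)$ clusters.
\end{proof}

\begin{theorem}
An $8$-ruling set can be computed w.h.p.\ in $O(\log\log\log n)$ rounds with $O(n^\delta)$ words per machine and $O(m+n^{1+\delta})$ total memory.
\end{theorem}
\begin{proof}
Let $T$ be as in Lemma~\ref{lem:local}. In this proof we use a larger value of $W$. Put
\[
K_1=n^{\delta/(10(T+1))},\qquad j=\bigl\lceil4\log\bigl(10(T+1)/\delta\bigr)\bigr\rceil=O(\log\log\log n),\qquad W=n^{\delta/(10j)} .
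\]
For large $n$, both $K_1$ and $W$ are at least $K_0$, and $(2W)^{j+1}\le n^{\delta/5}$.

\emph{Stage 1: a dominating set of low degree.} This is the sparsification of~\cite{KP12}. Start with $D=\emptyset$ and $\Delta=n$. While $\Delta\ge1$, sample each remaining node with probability $\min\{1,W/(4\Delta)\}$ and add the sampled nodes to $D$. Then delete them and their neighbors, and divide $\Delta$ by $\sqrt W$.

A node whose remaining closed neighborhood has more than $\Delta/\sqrt W$ nodes survives an iteration with probability at most $e^{-\sqrt W/4}$. So w.h.p.\ $\Delta$ always bounds the sizes of the remaining closed neighborhoods, and no node is left after the $O(j)$ iterations. By Lemma~\ref{lem:chernoff}, w.h.p.\ every sampled node has at most $W/2$ neighbors sampled in the same iteration. Nodes sampled in different iterations are not adjacent. Hence $D$ dominates $G$, and closed neighborhoods in $G[D]$ have at most $W$ nodes.

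\emph{Stage 2: merging.} Run Lines~\ref{line:init}--\ref{line:endinner} of Algorithm~\ref{alg:main} with $I=\emptyset$, $A=D$, and $\Delta=W$, but leave the loop as soon as $K\le K_1$. Since $(4/5)^j\le\delta/(10(T+1))$, there are at most $j$ merges. After $i$ merges a cluster has at most $(2W)^iW\le n^{\delta/5}$ nodes. Thus no cluster is ever overloaded, every cluster fits on a machine, and the stage takes $O(j)$ rounds. Inside the loop we have $K_0\le K\le W$, so the proofs of Lemmas~\ref{lem:play} and~\ref{lem:merge} apply. As in Lemma~\ref{lem:uncovered}, w.h.p.\ no node is set aside. Every node of $D$ is now within $3$ hops of $I$ or is a member of one of two $K_1$-sparse families.

\emph{Stage 3: exponentiation.} Let $Z=\Pack(\cP_1)$. Every member of $\cP_1$ is within $2$ hops of $Z$, and by~\eqref{eq:pack} the graph $G[Z]$ has degree at most $K_1$. Since $(K_1+1)^{T+1}\le n^{\delta/5}$, Lemmas~\ref{lem:local} and~\ref{lem:gather} give a $5$-ruling set of $G[Z]$ in $O(\log T)=O(\log\log\log n)$ rounds with $O(n^{1+\delta})$ total memory. Add it to $I$, and deactivate all nodes within $7$ hops of $I$. These include all members of $\cP_1$. Then do the same for what remains of $\cP_2$.

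Only active nodes join $I$, so it is independent. Every node of $D$ is within $7$ hops of $I$, and $D$ dominates $G$.
\end{proof}

\section{Concentration Inequalities and Known Tools}\label{sec:tools}
\begin{lemma}[Chernoff Bounds]\label{lem:chernoff}
Let $X$ be a sum of independent $\{0,1\}$ random variables.
\begin{enumerate}
\item If $\mathbb E[X]\le\mu$, then $\Pr[X\ge2\mu]\le e^{-\mu/3}$.
\item If $\mathbb E[X]\ge\mu$, then $\Pr[X\le\mu/2]\le e^{-\mu/8}$ and $\Pr[X=0]\le e^{-\mu}$.
\end{enumerate}
\end{lemma}

\begin{theorem}[MIS in the LOCAL Model \cite{Gha16,RG20}; see also \cite{GHMN26}]\label{thm:mis}
For every constant $a'$ there are a constant $c$ and a randomized LOCAL algorithm with the following property. Given a size parameter $N$ and a degree bound $d\ge2$, it stops within $c\log d+(\log\log N)^c$ rounds. On graphs with at most $N$ nodes and maximum degree at most $d$, it outputs an MIS with probability at least $1-N^{-a'}$. Each node uses $\poly(\log N)$ random bits, from which it also draws its identifier.
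\end{theorem}

\begin{lemma}[Graph Exponentiation \cite{LW10}]\label{lem:gather}
Let $N\le n$, $T\ge2$, and $(d+1)^{T+1}\le N^{\delta/5}$. A $T$-round LOCAL algorithm with $\poly(\log N)$ random bits per node can be simulated on a graph of maximum degree $d$ in $O(\log T)$ MPC rounds, using $O(N^\delta)$ words per node.
\end{lemma}
\begin{proof}
Each node repeatedly doubles the radius of the ball it knows, up to $T+1$, by requesting the balls of the nodes in it. A ball has at most $N^{\delta/5}$ nodes, and its edges and random bits take $O(N^{2\delta/5})$ words. So a node sends and receives $O(N^{3\delta/5})$ words per step. The final ball determines its output.
\end{proof}

\end{document}
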